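\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\by}{\mathbf{y}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\numberwithin{equation}{section}

\begin{document}

\title[Strichartz estimates]{Strichartz estimates for one-dimensional Schr\"odinger operators with square integrable potentials}
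\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study global-in-time Strichartz estimates for the Schr\"odinger equation on the line with a slowly decaying potential. For an arbitrary real potential in $L^1+L^2$ we prove that all non-endpoint estimates hold once a set of momenta of arbitrarily small measure is removed. No smoothness, sign or smallness is assumed. The exponent $2$ cannot be increased, and the removed set may have to be dense in an interval. Nothing has to be removed from a compact interval near which the Weyl functions have continuous non-real boundary values. We also answer a question raised by Kawamoto and Mizutani: for smooth long-range potentials all Strichartz estimates hold above any positive energy, but they can fail at zero energy even if the potential is positive and monotone in $|x|$. The main tool is a nonlinear version of Rubio de Francia's inequality for transfer matrices.
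\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the rate of dispersion in the Cauchy problem
\begin{equation}\label{SE}
\ii\partial_t u=Hu,\qquad H=-\partial_x^2+V(x),\qquad u(\cdot,0)=f\in L^2(\R),
\end{equation}
when the real potential $V$ decays slowly. The usual way to measure this rate is by the \emph{Strichartz estimates}
\begin{equation}\label{Str}
\|\ee^{-\ii tH}Pf\|_{L^q_t(\R;L^r_x(\R))}\le C\|f\|_2,\qquad \frac2q+\frac1r=\frac12,\quad 2\le r\le\infty,
\end{equation}
where $P$ is a spectral projection of $H$. The pair $(q,r)=(4,\infty)$ is called the endpoint. If
\begin{equation}\label{sr}
\int_\R(1+|x|)|V(x)|\dd x<\infty,
\end{equation}
then \eqref{Str} holds for the projection $P_{\mathrm{ac}}$ on the absolutely continuous (a.c.) subspace \cite{We00,GS04,EKMT16}. For $V\in L^1$ it holds at high energies \cite{GS04}. These results treat $V$ as a perturbation of the free motion, as does the method of \cite{RS04}, and they stop at $L^1$.

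For long-range potentials the known results need bounds on the derivatives of $V$. Mizutani \cite{Mi20} treats smooth repulsive potentials in higher dimensions. Kawamoto and Mizutani \cite[Section 1]{KM24} point out that in dimension one the validity of \eqref{Str} for long-range potentials is open, both for repulsive $V$ and, with $P=P_{\mathrm{ac}}$, for general $V$. Since then Hoshiya and Taira \cite{HT26} have proved it for negative potentials with $-V\asymp\langle x\rangle^{-\gamma}$ and $V^{(l)}=O(\langle x\rangle^{-\gamma-l})$, $0<\gamma<2$, by the WKB method.

Spectral theory reaches much further. By the theorem of Deift and Killip \cite{DK99} the a.c.\ spectrum fills $[0,\infty)$ for every $V\in L^1+L^2$, while for each $p>2$ there are potentials in $L^p$ with pure point spectrum (see \cite{KLS98}). For $V\in L^p$, $p<2$, Christ and Kiselev obtained WKB asymptotics at almost every energy \cite{CK01} and modified wave operators \cite{CK02}. These statements carry no rate of decay, and we know of no global estimate \eqref{Str} for general $V\in L^p$ with any $p>1$. There are two obstacles. First, singular spectrum may be densely embedded in $[0,\infty)$ \cite{Si97,KS09}, so that the generalized eigenfunctions have no regularity in the energy and stationary phase is not available. Second, at $p=2$ their usual pointwise asymptotics break down: Denisov \cite{De26} has found square summable coefficients for which the nonlinear Fourier transform, the model for these eigenfunctions, diverges at every point. (For the modulus of the transform see \cite{Po26}.)

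We show that \eqref{Str} nevertheless holds in the whole Deift--Killip class, for all $r<\infty$, after an arbitrarily small set of energies is removed (Theorem \ref{main}). In general such a set has to be removed (Theorem \ref{counter}). For the smooth potentials of \cite{KM24} a much simpler argument shows that only a neighborhood of zero has to be removed (Theorem \ref{BV}), and an example shows that this too is necessary.

Our approach combines complex analysis of transfer matrices with Fourier restriction theory. To an interval $I$ of energies we attach the point $z_I$ at height $|I|$ above it, and we conjugate the transfer matrix by the Weyl solution at $z_I$. The conjugated matrix is controlled by an entropy which is additive in $x$. This part adapts ideas of Bessonov and Denisov \cite{BD21} on orthogonal polynomials, namely the entropy at a point, its splitting, and the resulting bound on mean oscillation. The use of harmonic measure to localize a sum rule in energy goes back to Killip \cite{Ki02}. The main new step is a comparison of the conjugations at two scales (Lemma \ref{gauge}). It gives a square function estimate for arbitrary partitions of the $x$-axis (Theorem \ref{square}), which is a nonlinear counterpart of Rubio de Francia's inequality \cite{RdF85}. As a result the WKB amplitude has finite quadratic variation \emph{in norm}, whether or not it converges pointwise. We then regard $x$ as the evolution variable, as Burq and Planchon do in \cite{BP06}, apply the transference principle for functions of bounded variation of Koch, Tataru, Hadac and Herr \cite{KT05,HHK09}, and sum over scales by the bilinear method of Tao, Vargas and Vega \cite{TVV98}.

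Here is the plan of the paper. Section \ref{sec not} collects notation and two standard facts, and Section \ref{sec res} contains the results. In Section \ref{sec sys} we pass to a first order system and define its entropy. The good sets of energies are found in Section \ref{sec reg}. Section \ref{sec conj} deals with the conjugation and Section \ref{sec sq} with the square function. A model problem is solved in Section \ref{sec model}, and the scales are summed in Section \ref{sec sum}. The two main theorems are proved in Section \ref{sec proof} and the remaining two in Section \ref{sec ex}. Section \ref{sec concl} lists what is left open.

\section{Notation and Auxiliaries}\label{sec not}

We write $\C^+$ for the upper half-plane, $F^\#(z)=\overline{F(\bar z)}$, $\langle x\rangle=(1+x^2)^{1/2}$, and $p'=p/(p-1)$. The characteristic function of a set $S$ is $1_S$, and $\mathcal M$ is the Hardy--Littlewood maximal operator. For an interval $J$ with center $c_J$, the concentric interval of length $a|J|$ is $aJ$, and
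\[
z_J=c_J+\ii|J|,\qquad B_J(a)=\{z\in\C^+:|z-c_J|<a|J|\}.
\]

Columns and $2\times2$ matrices are set in boldface, except for the Pauli matrices $\sigma_1,\sigma_3$. For a column $\bw$ put $[\bw]=|w_1|^2-|w_2|^2$. For $\bM\in SU(1,1)$ put $d(\bM)=\log\|\bM\|$. Then
\begin{equation}\label{d}
d(\bM^{-1})=d(\bM),\quad d(\bM\bM')\le d(\bM)+d(\bM'),\quad |M_{11}|=\cosh d(\bM).
\end{equation}

\begin{lemma}\label{Herg}
Let $\Lambda_1,\dots,\Lambda_N$ be analytic in $B_J(4)$ with nonnegative real parts. Let $\Lambda=(\Lambda_j)\in\C^N$, $h=\sum_j\re\Lambda_j$, and let $\mu$ be the restriction to $3J$ of the boundary measure of $h$. Then, with absolute constants,
\begin{enumerate}
\item $|J|^{-1}\mu(3J)+|J|^{-2}\iint_{B_J(3)}h\lesssim h(z_J)$;
\item $h(z_{J'})\lesssim h(z_J)+\mathcal M\mu(\lambda)$ whenever $\lambda\in J'\subset J$;
\item the union of the intervals $J'\subset J$ with $\|\Lambda(z_{J'})-\Lambda(z_J)\|_{\ell^2}>\tau$ has measure $\lesssim|J|h(z_J)/\tau$;
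\item $\sum_j|\Lambda_j(z_{J'})-\Lambda_j(z_J)|\lesssim h(z_J)$ if $J'$ is a half of $J$.
\end{enumerate}
\end{lemma}

\begin{proof}
The conformal map of a half-disc onto $\C^+$ continues analytically across the diameter. Hence the Herglotz representation gives, for fixed $1<a<b<4$ and $z\in B_J(a)$,
\[
\Lambda_j(z)=\ii\im\Lambda_j(z_J)+\frac1{\pi\ii}\int_{|s-c_J|<b|J|}\frac{\dd\mu_j(s)}{s-z}+O(\re\Lambda_j(z_J)),
\]
where the boundary measure $\mu_j$ of $\re\Lambda_j$ has mass $\lesssim|J|\re\Lambda_j(z_J)$ on the interval of integration. Take $(a,b)=(3,7/2)$ for (1) and $(a,b)=(5/4,3/2)$ for the rest. Item (3) is then the weak type $(1,1)$ bound for the nontangential maximal function of the Cauchy integral of an $\ell^2$-valued measure.
\end{proof}

Let $\psi_\pm$ be the solutions of
\begin{equation}\label{ODE}
-\psi''+V\psi=\lambda\psi,\qquad\lambda=k^2,
\end{equation}
which are square integrable at $\pm\infty$ for $\lambda\in\C^+$, and let $m_\pm=\pm\psi_\pm'(0)/\psi_\pm(0)$ be the Weyl functions. Suppose that on a Borel set $S\subset(0,\infty)$ the limits $m_\pm(\lambda+\ii0)/k$ exist and stay in a compact subset of $\C^+$. The entries of the Weyl matrix of $H$ are, up to signs and constant factors,
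\[
\frac1{m_++m_-},\qquad\frac{m_+-m_-}{m_++m_-},\qquad\frac{m_+m_-}{m_++m_-}.
\]
Therefore the spectrum on $S$ is purely a.c., and the eigenfunction expansion \cite[Chapter 9]{Te14} reads
\begin{equation}\label{exp}
\ee^{-\ii tH}1_S(H)f(x)=\int_{k^2\in S,\ k>0}\ee^{-\ii tk^2}\psi(x,k)\dd k,
\end{equation}
where $\psi(\cdot,k)$ solves \eqref{ODE} and
\begin{equation}\label{Pl}
\int\left(|\psi(0,k)|^2+|\psi'(0,k)/k|^2\right)\dd k\le C\|1_S(H)f\|_2^2 .
\end{equation}
The constant depends only on the compact subset of $\C^+$.

\section{Our class of potentials and main results}\label{sec res}

All potentials are real, and $H$ is defined by its quadratic form. Our main result is the following.

\begin{theorem}[Strichartz estimates at almost every energy]\label{main}
Let $V\in L^1(\R)+L^2(\R)$.
\begin{enumerate}
\item For every $\delta_0>0$ there is a closed set $S\subset(0,\infty)$ with
\[
|\{k>0:k^2\notin S\}|<\delta_0
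\]
such that \eqref{Str} holds with $P=1_S(H)$ for all $2\le r<\infty$.
\item For $f$ in a dense subspace of the a.c.\ subspace of $H$,
\[
\ee^{-\ii tH}f\in L^4_tL^\infty_x\quad\text{and}\quad \ee^{-\ii tH}f\in L^q(\R^2)\ \text{ for all }4<q<\infty.
\]
\end{enumerate}
\end{theorem}

No exceptional set is needed where the limiting absorption principle holds, even with no modulus of continuity.

\begin{theorem}\label{LAP}
Let $V\in L^1(\R)+L^2(\R)$. Suppose that $m_\pm$ extend continuously from $\C^+$ to an open set $\Omega\subset(0,\infty)$ and that $\im m_\pm>0$ on $\Omega$. Then \eqref{Str} holds with $P=1_S(H)$ for every compact $S\subset\Omega$ and all $2\le r<\infty$.
\end{theorem}

The next two statements are elementary by comparison.

\begin{theorem}\label{BV}
Let $V=V_1+V_2$, where $V_1,V_2'\in L^1(\R)$ and $V_2(x)\to0$ as $|x|\to\infty$. Then \eqref{Str} holds with $P=1_{[\lambda_0,\infty)}(H)$ for every $\lambda_0>0$ and all $2\le r\le\infty$.
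\end{theorem}

\begin{theorem}\label{counter}
\begin{enumerate}
\item For every $\gamma\in(0,2)$ there is a smooth even potential, nonincreasing in $|x|$, with $V\asymp\langle x\rangle^{-\gamma}$ and $V^{(l)}=O(\langle x\rangle^{-\gamma-l})$ for all $l$, such that $H$ is purely a.c.\ and \eqref{Str} with $P=P_{\mathrm{ac}}$ fails for every $r>2$.
\item There is $V\in L^2(\R)$ such that \eqref{Str} with $P=1_J(H)P_{\mathrm{ac}}$ fails for every open interval $J\subset[1,2]$ and every $r>2$.
\end{enumerate}
\end{theorem}

\begin{remark}
The potentials of \cite[Assumption A]{KM24} satisfy the hypothesis of Theorem \ref{BV}, and they include the example in Theorem \ref{counter}(1) when $\gamma>1/2$. So the answer to the question raised there is negative for $P_{\mathrm{ac}}$ and positive for every projection that stays away from zero energy. The example also shows that the power of the weight in \eqref{sr} cannot be lowered.
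\end{remark}

\begin{remark}
The class $L^2$ in Theorem \ref{main} cannot be replaced by $L^p$ with $p>2$. Indeed, the spectrum may then be pure point \cite{KLS98}, in which case no nonzero solution of \eqref{SE} lies in $L^q_tL^r_x$ with $q<\infty$. The range $q>4$ in (2) is optimal already for $V=0$. By Theorem \ref{counter}(2), the set $S$ may have to be nowhere dense in an interval.
\end{remark}

\section{First order system and its entropy}\label{sec sys}

By scaling it will be enough to consider energies near $1$. Put
\[
D=\{|\lambda-1|<1/4\},\qquad D^+=D\cap\C^+,\qquad\Delta=[1-2^{-7},1+2^{-7}).
\]
A \emph{dyadic interval} is one obtained from $\Delta$ by repeated halving. In Sections \ref{sec sys}--\ref{sec sum} we work on $[0,\infty)$. We set $v(x)=\int_n^{n+1}|V|$ for $n\le x<n+1$ and assume that
\begin{equation}\label{small}
\nu:=\|v\|_{L^2(0,\infty)}\le\nu_0,
\end{equation}
where $\nu_0$ is a small absolute constant. No constant in these sections depends on $V$.

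For a solution of \eqref{ODE} put
\[
\by(n)=\frac12\begin{pmatrix}\psi(n)+\psi'(n)/\ii k\\ \psi(n)-\psi'(n)/\ii k\end{pmatrix}.
\]
Then $\by(n+1)=\bT_n\by(n)$, where $\bT_n=\ee^{\ii k\sigma_3}+O(v(n))$ is analytic for $|\lambda-1|<1/2$, $\det\bT_n=1$, and $\bT_n=\sigma_1\bT_n^\#\sigma_1$. Taking the principal logarithm of $\bT_n$, we see that $\by(n)$ are the values at the integers of a solution of
\begin{equation}\label{sys}
\by'=\begin{pmatrix}\ii\theta&\beta\\ \beta^\#&-\ii\theta\end{pmatrix}\by,\qquad\theta=\theta^\#=\sqrt\lambda+O(v),\quad\beta=O(v).
\end{equation}
The coefficients are constant in $x$ on each $[n,n+1)$, and the $O(v)$ bounds may be differentiated in $\lambda\in D$. Let $\bT(x,y;\lambda)$ be the matrix taking $\by(y)$ to $\by(x)$. It belongs to $SU(1,1)$ for real $\lambda$.

With a constant $C_1$ to be chosen, put
\[
\vartheta=\theta-C_1v^2\lambda,\qquad\Theta(x,\lambda)=\int_0^x\vartheta(y,\lambda)\dd y,\qquad\bw=\ee^{-\ii\Theta}\by .
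\]
For $\lambda\in D$ with $\eta=\im\lambda\ge0$, a direct computation gives
\[
-[\bw]'=2C_1\eta v^2|w_1|^2+2\im(\theta+\vartheta)|w_2|^2-2\re\left\{(\beta(\lambda)-\beta(\bar\lambda))\overline{w_1}w_2\right\}.
\]
The last term is $O(\eta v|w_1w_2|)$. We fix $C_1$ large and then $\nu_0$ small, so that
\begin{equation}\label{theta}
\eta/3\le\im\theta,\ \im\vartheta\le\eta\ \text{ in }D^+,\qquad 1/3\le\partial_\lambda\vartheta\le1,\ \ -\partial_\lambda^2\vartheta\asymp1\ \text{ on }D\cap\R,
\end{equation}
and, for every solution,
\begin{equation}\label{mono}
-[\bw]'\asymp\eta\left(v^2|w_1|^2+|w_2|^2\right).
\end{equation}

Let $z\in D^+$. By \eqref{mono}, the solution equal to $(1,0)^T$ at $x=N$ has $[\bw]\ge1$ on $[0,N]$. Divide it by $w_1(0)$ and let $N\to\infty$ along a subsequence, using Montel's theorem. We get a solution, analytic in $z$, with $w_1(0)=1$ and $[\bw(x)]\ge0$ for all $x$. From now on $\bw(x,z)$ denotes this solution, and
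\[
R(x,z)=w_2(x,z)/w_1(x,z)
\]
is its \emph{reflection coefficient}. If $|w_2(x)|\ge|w_1(x)|/2$, then $|w_2|\gtrsim|\bw(x)|$ on an interval of fixed length to the right of $x$. So \eqref{mono} gives $[\bw(x)]\gtrsim\im z\,|\bw(x)|^2$ in all cases, that is,
\begin{equation}\label{apriori}
1-|R(x,z)|^2\gtrsim\im z .
\end{equation}
Also $w_2\in L^2$ and $|w_1|^2\le1+|w_2|^2$, so that $\ee^{\ii\Theta}\bw\in L^2$. Thus $\bw$ corresponds to $\psi_+$, and
\begin{equation}\label{Rm}
R(0,z)=\frac{\ii\sqrt z-m_+(z)}{\ii\sqrt z+m_+(z)}.
\end{equation}

Following \cite{BD21}, we give the name \emph{entropy} to the quantities
\[
\kappa(x,y;z)=\log\frac{[\bw(x,z)]}{[\bw(y,z)]}\ge0\quad(x\le y),\qquad\K(z)=\kappa(0,\infty;z).
\]
They are additive in the interval $[x,y]$, and by \eqref{mono}
\begin{equation}\label{K}
\K(z)\asymp\im z\int_0^\infty\frac{v^2+|R(x,z)|^2}{1-|R(x,z)|^2}\dd x .
\end{equation}

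\begin{lemma}\label{U}
The function $U(z)=\K(z)-\log(1-|R(0,z)|^2)$ is harmonic in $D^+$, and $U(z_\Delta)\lesssim\nu^2$.
\end{lemma}

\begin{proof}
The function $R$ is a bounded solution of the Riccati equation
\begin{equation}\label{Ric}
R'=\beta^\#-2\ii\theta R-\beta R^2 .
\end{equation}
Hence $|R(x,z)|\lesssim\int_x^\infty\ee^{-2(y-x)\im z/3}v(y)\dd y$. It follows that $R(x,z)\to0$ as $x\to\infty$ and that $\|R\|_2+\|R\|_\infty\lesssim\nu/\im z$. By \eqref{K} this gives the bound at $z_\Delta$. Moreover
\[
U(z)=-\lim_{x\to\infty}\log[\bw(x,z)]=-\lim_{x\to\infty}\log|w_1(x,z)|^2
\]
locally uniformly, and $w_1(x,\cdot)$ is analytic and has no zeros.
\end{proof}

\section{Regular sets of energies}\label{sec reg}

For a dyadic interval $J$ introduce the matrix
\begin{equation}\label{G}
\bG_J(x)=\frac1{\sqrt{[\bw]}}\begin{pmatrix}w_1&\overline{w_2}\\ w_2&\overline{w_1}\end{pmatrix}\in SU(1,1),\qquad\bw=\bw(x,z_J).
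\end{equation}
We have $\|\bG_J(x)\|^2=(1+|R|)/(1-|R|)$ with $R=R(x,z_J)$, and $\bG_J(0)$ is a smooth function of $R(0,z_J)$.

Let $I_0$ be a dyadic interval and $S\subset I_0$ a Borel set. A dyadic interval $J\subset I_0$ is called \emph{good} if it meets $S$. We say that $S$ is \emph{$\eps$-regular in $I_0$} if
\begin{equation}\label{reg}
\K(z_J)\le\eps^2\quad\text{and}\quad d\left(\bG_J(0)^{-1}\bG_{I_0}(0)\right)\le\eps\quad\text{for all good }J.
\end{equation}

We call a set $S\subset\Delta$ \emph{uniform} if $\K(z)\to0$ and $R(0,z)\to R(0,\lambda)$ as $z\to\lambda$ in the cone $|\re z-\lambda|\le\im z$, uniformly in $\lambda\in S$, and if $\sup_S|R(0,\lambda)|<1$. The point $z_J$ lies in this cone whenever $\lambda\in J$. Hence, if $S$ is uniform and $\eps>0$, then $S\cap I_0$ is $\eps$-regular in $I_0$ for all sufficiently short $I_0$.

\begin{lemma}\label{uniform}
\begin{enumerate}
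\item There are compact uniform sets $S$ with $|\Delta\setminus S|$ arbitrarily small.
\item If $R(0,\cdot)$ extends continuously to a real neighborhood of $\overline S$ and has modulus less than $1$ there, then $S$ is uniform.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Fatou's theorem $U$ and $R(0,\cdot)$ have finite nontangential limits almost everywhere. Since $\K\ge0$, we get $|R(0,\lambda)|<1$ at these points, and $\K$ has a limit $\K(\lambda)$ too. The form $[\,\cdot\,]$ is conserved for real $\lambda$, so $\kappa(0,n;z)\to0$ as $z\to\lambda$ for each $n$. Hence $\K(\lambda)\le U_n(\lambda)$ almost everywhere, where $U_n$ is the function $U$ of the potential $V(n+\cdot)$. By Lemmas \ref{Herg}(1) and \ref{U}, $\int_\Delta U_n\to0$. Thus $\K(\lambda)=0$ almost everywhere, and Egorov's theorem applies.

(2) Let $J$ be a short interval centered at $\lambda\in\overline S$ and put $b=\sup_{6J}\log(1-|R(0,\cdot)|^2)^{-1}$. The function $u_x=-\log|w_1(x,\cdot)|^2$ is harmonic in $D^+$ and continuous up to $6J$. Since $|w_1|^2\ge[\bw]$, we have $u_x\le U$ in $D^+$ and $u_x\le b$ on $6J$. So $(u_x-b)_+$, continued by zero to the lower half-plane, is subharmonic in the disc with diameter $6J$. By the mean value inequality and Lemma \ref{Herg}(1), it is $\lesssim U(z_J)$ in $B_J(2)$. By the maximum principle it is $\lesssim U(z_J)\im z/|J|$ in $B_J(1)$. Letting $x\to\infty$ we get $\limsup_{z\to\lambda}U(z)\le b$. Now shrink $J$. This gives $\K(z)\to0$ as $z\to\lambda$ in $D^+$, and uniformity follows from the compactness of $\overline S$.
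\end{proof}

\section{Conjugation of the transfer matrix}\label{sec conj}

For a dyadic interval $J$ and $0\le x\le y$ put $\phi=\Theta(y,\lambda)-\Theta(x,\lambda)$ and
\[
\bM_J(x,y;\lambda)=\bG_J(x)^{-1}\bT(x,y;\lambda)\bG_J(y),\qquad\bN_J=\ee^{\ii\phi}\bM_J .
\]
Denote by $\alpha_J$ the upper left entry of $\bN=\bN_J$. Let $\im\lambda\ge0$. By \eqref{mono}, $[\bN\boldsymbol\xi]\ge[\boldsymbol\xi]$ for all columns $\boldsymbol\xi$. This implies
\begin{equation}\label{expand}
|\alpha_J|^2\ge1+\max\left\{|N_{21}|^2,|N_{12}|^2\right\}.
\end{equation}
Indeed, for $N_{21}$ take $\boldsymbol\xi=(1,0)^T$. For $N_{12}$ let $\tau=|N_{11}|^2-|N_{12}|^2$. The choice $\boldsymbol\xi=(N_{12},-N_{11})^T$ gives $\tau\ge|\det\bN|^2>0$, and the choice $\boldsymbol\xi=(\overline{N_{11}},-\overline{N_{12}})^T$ gives $\tau^2\ge\tau$.

By \eqref{G}, the first column of $\bN_J$ at $\lambda=z_J$ is $(\ee^{\kappa/2},0)^T$ with $\kappa=\kappa(x,y;z_J)$. So there is a branch
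\[
\Lambda_J(x,y;\lambda)=\log\alpha_J(x,y;\lambda),
\]
analytic in $D^+$ and continuous up to $D\cap\R$, such that
\begin{equation}\label{Lam}
\re\Lambda_J\ge0,\qquad\Lambda_J(x,y;z_J)=\kappa(x,y;z_J)/2 .
\end{equation}

From here to the end of Section \ref{sec sum}, $S$ is $\eps$-regular in $I_0$ and $\eps\le1/10$. For a good interval $I$ and real $\lambda$ we define the \emph{amplitude} $\bY_I\in SU(1,1)$ by
\begin{equation}\label{Y}
\bT(x,0;\lambda)=\bG_I(x)\,\ee^{\ii\Theta(x,\lambda)\sigma_3}\,\bY_I(x,\lambda)\,\bG_I(0)^{-1}.
\end{equation}

\begin{lemma}\label{JN}
There are absolute constants $c,C>0$ such that for all good $I$ and all $x\ge0$,
\[
\int_{I\cap S}\|\bY_I(x,\lambda)\|^{c/\eps}\dd\lambda\le C|I|,\qquad\|\bG_I(x)\|\le C|I_0|^{-1/2}|I|^{-C\eps}.
\]
Moreover $\|\bG_I(0)\|\le C|I_0|^{-1/2}$.
\end{lemma}

\begin{proof}
For good $J$ put $F_J(\lambda)=d(\bM_J(0,x;\lambda))=\log\|\bY_J(x,\lambda)\|$. By \eqref{d}, $F_J\lesssim h+\sqrt h$ with $h=\re\Lambda_J(0,x;\cdot)$. By \eqref{Lam}, \eqref{reg} and Lemma \ref{Herg}(1), the mean of $F_J$ over $J$ is $O(\eps)$. Let $a_J=d(\bG_J(x)^{-1}\bG_I(x))$. By \eqref{d} and \eqref{reg}, $|F_I-a_J|\le F_J+2\eps$. Hence
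\begin{equation}\label{BMO}
\frac1{|J|}\int_J|F_I-a_J|\dd\lambda\lesssim\eps\quad\text{for all good }J\subset I,\qquad a_I=0 .
\end{equation}
Now run the stopping time proof of the John--Nirenberg inequality on $I$, discarding at each step the stopping intervals that do not meet $S$. It uses only \eqref{BMO}, and it gives $|\{\lambda\in I\cap S:F_I>Cn\eps\}|\le2^{-n}|I|$ for $n\ge1$. This is the first claim.

If $J$ is a good half of $I$, then \eqref{BMO} gives $a_J\lesssim\eps$. Also $\|\bG_{I_0}(x)\|^2\lesssim1/|I_0|$ by \eqref{apriori}. Descending from $I_0$ to $I$ we get the second claim. The last one follows from \eqref{reg}.
\end{proof}

The next lemma says that on a subinterval $J$ of $I$ the function $\re\Lambda_I$ is bounded, up to an error which is controlled by the entropy at $z_J$. The bound is linear, so it can be summed over any number of disjoint intervals $[x,y]$.

\begin{lemma}\label{gauge}
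Let $J\subset I$ be good and $x<y$. Put $h=\re\Lambda_I(x,y;\cdot)$ and $\tilde h=\re\Lambda_J(x,y;\cdot)$. Then
\[
h(\lambda)\lesssim h(z_J)+\tilde h(z_J)+\tilde h(\lambda),\qquad\lambda\in3J.
\]
\end{lemma}

\begin{proof}
Suppose first that $(y-x)|J|\le6$. The off-diagonal entries of $\bM_I$ are $b$ and $b^\#$, with $b$ analytic in $D$. For $0\le\im z\le|J|$ we have $|\ee^{\ii\phi}|\ge\ee^{-6}$ by \eqref{theta}. So by \eqref{expand} the subharmonic function $\log(1+|b|^2)$ is $\lesssim h(z)$ at both $z$ and $\bar z$. On the real line it equals $2h$. The mean value inequality on the disc of radius $|J|$ about $\lambda$, together with Lemma \ref{Herg}(1), gives $h(\lambda)\lesssim h(z_J)$.

Suppose now that $(y-x)|J|>6$. Then $|\ee^{2\ii\phi(z_J)}|\le\ee^{-4}$. We have $\bN_I=\mathbf P\bN_J\mathbf Q$, where
\[
\mathbf P=\bG_I(x)^{-1}\bG_J(x),\qquad\mathbf Q=\bG_J(y)^{-1}\bG_I(y)
\]
are constant matrices in $SU(1,1)$. Write the first row of $\mathbf P$ as $P_{11}(1,a)$ and the first column of $\mathbf Q$ as $Q_{11}(1,b)^T$. Then
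\[
L:=\log|P_{11}Q_{11}|=-\tfrac12\log\left\{(1-|a|^2)(1-|b|^2)\right\}\ge\tfrac12\left(|a|^2+|b|^2\right).
\]
At $z_J$ the matrix $\bN_J$ is upper triangular with determinant $\ee^{2\ii\phi}$. Therefore, at this point,
\[
\alpha_I=P_{11}Q_{11}\alpha_J\left(1+\zeta b+ab\,\ee^{2\ii\phi}\alpha_J^{-2}\right),\qquad\zeta=(\bN_J)_{12}/\alpha_J .
\]
By \eqref{expand}, $|\zeta|^2\le1-|\alpha_J|^{-2}\le2\tilde h(z_J)\le\eps^2$. Since $\log|1+\xi|\ge-2|\xi|$ for $|\xi|\le1/2$, we get
\[
h(z_J)\ge L-2|\zeta b|-2\ee^{-4}|ab|\ge L-\tfrac14|b|^2-4|\zeta|^2-2\ee^{-4}L\ge\tfrac14L-8\tilde h(z_J).
\]
On the other hand, for real $\lambda$, \eqref{d} and the inequality $\log\cosh3t\le9\log\cosh t$ give
\[
h(\lambda)\le\log\cosh\left(d(\mathbf P)+d(\bM_J)+d(\mathbf Q)\right)\le9\bigl(L+\tilde h(\lambda)\bigr).
\]
The lemma follows from the last two displays.
\end{proof}

\section{Square function estimate}\label{sec sq}

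\begin{theorem}\label{square}
Let $I$ be good and $0\le x_0<\dots<x_N$. Put $\Lambda_j=\Lambda_I(x_{j-1},x_j;\cdot)$, $\Lambda=(\Lambda_j)$ and $W=\sum_j\re\Lambda_j$. Then for every $p<\infty$
\[
\int_{I\cap S}\left(W+\|\Lambda\|_{\ell^2}\right)^p\dd\lambda\le C_p|I|,
\]
where $C_p$ depends only on $p$.
\end{theorem}

\begin{proof}
Let $J\subset I$ be good and put $\widetilde W=\sum_j\re\Lambda_J(x_{j-1},x_j;\cdot)$. By \eqref{Lam} and the additivity of the entropy, $\widetilde W(z_J)\le1$. Hence $\int_{3J}\widetilde W\lesssim|J|$. Summing the bound of Lemma \ref{gauge} over $j$ and using Lemma \ref{Herg}(2), we get
\begin{equation}\label{step}
W(z_{J'})\le C_2\left(W(z_J)+1+\mathcal M(1_{3J}\widetilde W)(\lambda)\right),\qquad\lambda\in J'\subset J,
\end{equation}
with an absolute constant $C_2\ge1$.

Let $B$ be a large absolute constant. We construct families $\mathcal F_n$ of disjoint good intervals such that
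\begin{equation}\label{gen}
W(z_J)\le B^n,\qquad\|\Lambda(z_J)\|_{\ell^2}\le B^{2n},\qquad J\in\mathcal F_n .
\end{equation}
By \eqref{Lam} we can take $\mathcal F_0=\{I\}$. Given $J\in\mathcal F_n$, select the maximal dyadic intervals $J'\subset J$ for which
\[
W(z_{J'})>3C_2B^n\qquad\text{or}\qquad\|\Lambda(z_{J'})-\Lambda(z_J)\|_{\ell^2}>B^{2n}.
\]
In the first case $\mathcal M(1_{3J}\widetilde W)>B^n$ on $J'$, by \eqref{step}. In the second case Lemma \ref{Herg}(3) applies. So the selected intervals have total length at most $CB^{-n}|J|$. Let $\mathcal F_{n+1}$ consist of the good selected intervals. The parent of a selected interval satisfies neither inequality, so Lemma \ref{Herg}(4) gives \eqref{gen} for $\mathcal F_{n+1}$ if $B$ is large.

Suppose that $\lambda\in S$ is covered by $\mathcal F_n$ but not by $\mathcal F_{n+1}$. Letting $J'$ shrink to $\lambda$, we get $W(\lambda)+\|\Lambda(\lambda)\|_{\ell^2}\le B^{2n+2}$. The total length of $\mathcal F_n$ is at most $C^nB^{-n(n-1)/2}|I|$, and the theorem follows.
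\end{proof}

For a sequence $g=(g_n)_{n\ge0}$ of functions of $\lambda$ put
\[
\|g\|_{\mathcal V^b(L^a)}=\sup_n\|g_n\|_a+\sup_{n_0<n_1<\cdots}\Bigl(\sum_j\|g_{n_j}-g_{n_{j-1}}\|_a^b\Bigr)^{1/b}.
\]

\begin{corollary}\label{var}
Let $1\le a<a_1<p_1<\infty$ and $b=\max\{2,a_1\}$, and let $\eps$ be small in terms of $a$ and $a_1$. If $I$ is good and the column $\bg$ vanishes outside $I\cap S$, then
\[
\|(\bY_I(n,\cdot)\bg)_n\|_{\mathcal V^b(L^a)}\le C|I|^{1/a-1/p_1}\|\bg\|_{p_1},
\]
where $C$ depends only on the exponents.
\end{corollary}

\begin{proof}
We take all norms with respect to $\mathrm d\lambda/|I|$. The bound for the first supremum follows from Lemma \ref{JN} and H\"older's inequality.

Given $n_0<\dots<n_N$, put $\bY_j=\bY_I(n_j,\cdot)$ and let $\Lambda_j$ be as in Theorem \ref{square}. By \eqref{Y}, the matrix $\bY_{j-1}\bY_j^{-1}\in SU(1,1)$ has upper left entry $\ee^{\Lambda_j}$. Considering the cases $|\Lambda_j|\le1$ and $|\Lambda_j|>1$ separately, we get
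\[
\|\bY_j-\bY_{j-1}\|\lesssim\omega_j\left(\|\bY_j\|+\|\bY_{j-1}\|\right),\qquad\omega_j=|\Lambda_j|+(\re\Lambda_j)^{1/2}.
\]
Lemma \ref{JN} and H\"older's inequality give $\|(\bY_j-\bY_{j-1})\bg\|_a\lesssim\|\omega_j\bg\|_{a_1}$ for each $j$. Since $b\ge a_1$ and $b\ge2$, Minkowski's inequality and Theorem \ref{square} yield
\[
\Bigl(\sum_j\|\omega_j\bg\|_{a_1}^b\Bigr)^{1/b}\le\Bigl\|\Bigl(\sum_j\omega_j^2\Bigr)^{1/2}\bg\Bigr\|_{a_1}\lesssim\|\bg\|_{p_1}.\qedhere
\]
\end{proof}

\section{Model problem}\label{sec model}

We first freeze the amplitude in \eqref{Y}. For $n=0,1,\dots$ and $t\in\R$ put
\[
Eg(n,t)=\int_\Delta\ee^{\pm\ii\Theta(n,\lambda)-\ii t\lambda}g(\lambda)\dd\lambda .
\]
The sign is arbitrary and may differ between two occurrences of $E$. We write $L^q\ell^r$ for $L^q_t(\R;\ell^r_n)$. Throughout this section $g$ and $\tilde g$ are supported in intervals $I$ and $\tilde I$ of length $\delta$ at distance at least $\delta$ from each other. The linear estimates \eqref{lin} and \eqref{linV} need no such restriction.

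\begin{lemma}\label{model}
For $2\le s\le\rho\le\infty$,
\begin{align}
\|Eg\|_{L^4\ell^\infty}&\lesssim\|g\|_2,\label{lin}\\
\|Eg\,E\tilde g\|_{L^s\ell^\rho}&\lesssim\delta^{-1/\rho}\|g\|_{s'}\|\tilde g\|_{s'}.\label{bil}
\end{align}
\end{lemma}

\begin{proof}
The kernel of $EE^*$ is $\int_\Delta\exp\ii\{\pm(\Theta(n,\lambda)-\Theta(m,\lambda))-t\lambda\}\dd\lambda$. By \eqref{theta} and van der Corput's lemma it is $O(|t|^{-1/2})$: use the first derivative of the phase if $|t|\ge2|n-m|$, and the second otherwise. The Hardy--Littlewood--Sobolev inequality gives \eqref{lin}, and hence \eqref{bil} for $(s,\rho)=(2,\infty)$.

Next let $s=\rho=2$. Up to a constant factor, the Fourier transform in $t$ of the product is
\[
\int\ee^{\ii\Psi_n(\lambda)}g(\lambda)\tilde g(\tau-\lambda)\dd\lambda,\qquad\Psi_n(\lambda)=\pm\Theta(n,\lambda)\pm\Theta(n,\tau-\lambda).
\]
Fix $\tau$. On the $\delta/4$-neighborhood of $I\cap(\tau-\tilde I)$ we have $|2\lambda-\tau|\ge\delta/2$. So by \eqref{theta}, for all choices of signs, $|(\Psi_n-\Psi_m)'|\gtrsim\delta|n-m|$ there. The higher derivatives are $O(|n-m|)$. Let $\chi\geq0$ be a smooth cutoff adapted to this neighborhood and equal to $1$ on $I\cap(\tau-\tilde I)$. Two integrations by parts give
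\[
\Bigl|\int\ee^{\ii(\Psi_n-\Psi_m)}\chi\dd\lambda\Bigr|\lesssim\delta(1+\delta^2|n-m|)^{-2}.
\]
By Schur's test, the square of the $\ell^2_n$ norm of the Fourier transform is $\lesssim\delta^{-1}\int|g(\lambda)\tilde g(\tau-\lambda)|^2\dd\lambda$. Integration in $\tau$ gives \eqref{bil} for $s=\rho=2$.

The case $s=\rho=\infty$ is trivial, and the rest follows by bilinear interpolation.
\end{proof}

Now we let the amplitude depend on $n$. For a sequence $g=(g_n)$ put $Eg(n,t)=(Eg_n)(n,t)$. The proof of the next lemma is the standard one of \cite{KT05,HHK09}.

\begin{lemma}\label{transfer}
For $1\le b<4$ and $2<s\le\rho<\infty$,
\begin{align}
\|Eg\|_{L^4\ell^\infty}&\lesssim_b\|g\|_{\mathcal V^b(L^2)},\label{linV}\\
\|Eg\,E\tilde g\|_{L^s\ell^\rho}&\lesssim_s\delta^{-1/\rho}\|g\|_{\mathcal V^2(L^{s'})}\|\tilde g\|_{\mathcal V^2(L^{s'})}.\label{bilV}
\end{align}
\end{lemma}

\begin{proof}
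Let $\|g\|_{\mathcal V^b(L^a)}=1$. For $l\ge0$ approximate $g$ by the step sequence which starts at $g_0$ and jumps to $g_n$ as soon as its distance from $g_n$ exceeds $2^{-l}$. It has at most $2^{bl}$ jumps. Taking differences, we get $g=\sum_lg^{(l)}$, where $g^{(l)}$ has $O(2^{bl})$ steps and values of norm $O(2^{-l})$.

If $s\le\rho$ and the sets $Z_i$ partition the range of $n$, then
\[
\|F\|_{L^s\ell^\rho}^s\le\sum_i\|1_{Z_i}F\|_{L^s\ell^\rho}^s .
\]
So \eqref{lin} gives $\|Eg^{(l)}\|_{L^4\ell^\infty}\lesssim2^{bl/4-l}$. Likewise, for $b=2$ and normalized $g,\tilde g$, we apply \eqref{bil} on the common steps of $g^{(l)}$ and $\tilde g^{(m)}$ and get
\[
\|Eg^{(l)}E\tilde g^{(m)}\|_{L^s\ell^\rho}\lesssim\delta^{-1/\rho}\,4^{\max\{l,m\}/s}\,2^{-l-m}.
\]
Both series converge.
\end{proof}

\section{Summation over scales}\label{sec sum}

For a column $\bg$ which vanishes outside $S$ put
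\[
\mathcal E\bg(n,t)=\int\ee^{-\ii t\lambda}\bT(n,0;\lambda)\bg(\lambda)\dd\lambda .
\]
For $V=0$ and $q=r$, the first part of the next theorem is the restriction theorem for the parabola of Fefferman \cite{Fe70} and Zygmund \cite{Zy74}.

\begin{theorem}\label{core}
Let either
\begin{enumerate}
\item $4<q\le r<\infty$ and $2/q+1/r=1/p'$, or
\item $(q,r)=(4,\infty)$ and $2<p<\infty$.
\end{enumerate}
There is $\eps>0$, depending only on the exponents, such that if $S$ is $\eps$-regular in $I_0$ then
\[
\|\mathcal E\bg\|_{L^q\ell^r}\le C\|\bg\|_p,
\]
where $C$ depends only on the exponents and $|I_0|$.
\end{theorem}

\begin{proof}
In case (2) use \eqref{Y} with $I=I_0$. The matrices $\bG_{I_0}(n)$ are bounded by \eqref{apriori}. So the claim follows from \eqref{linV} and Corollary \ref{var} with $a=2$, $p_1=p$ and $2<a_1<\min\{p,4\}$.

In case (1) put $s=q/2$ and $\rho=r/2$. Then $2<s\le\rho<\infty$ and
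\begin{equation}\label{exps}
\frac1{\rho'}<\frac2p=\frac2{s'}-\frac1\rho<\frac2{s'} .
\end{equation}
Fix $p_1\in(s',p)$. Assume first that $|\bg|\le1_F$ for some $F\subset S$. Let $u$ be a component of $\mathcal E\bg$, and let $u_I$ be the same component of $\mathcal E(1_I\bg)$. Write $I\sim\tilde I$ if $I,\tilde I\subset I_0$ are dyadic intervals of equal length whose closures are disjoint while those of their parents are not. Then
\[
u^2=\sum_\delta\ \sum_{I\sim\tilde I,\ |I|=\delta}u_Iu_{\tilde I},
\]
and only good intervals contribute.

\emph{One pair.} Let $I\sim\tilde I$ have length $\delta$ and put $\tau=|F\cap(I\cup\tilde I)|/\delta$. By \eqref{Y}, $u_I$ is a sum of two terms. Each is an entry of $\bG_I(n)$ times $Eg$, where $g_n$ is a component of $\bY_I(n,\cdot)\bG_I(0)^{-1}1_I\bg$. By Lemma \ref{JN} and Corollary \ref{var} with $a=s'<a_1<\min\{2,p_1\}$,
\[
\|g\|_{\mathcal V^2(L^{s'})}\lesssim A:=\delta^{1/s'}\tau^{1/p_1}.
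\]
The same holds for $\tilde I$. Let
\[
Z=\{n:|R(n,z_I)|>1/2\ \text{ or }\ |R(n,z_{\tilde I})|>1/2\}.
\]
Outside $Z$ the matrices $\bG_I(n)$ and $\bG_{\tilde I}(n)$ have norm at most $\sqrt3$. So by \eqref{bilV} this part of $u_Iu_{\tilde I}$ has norm $\lesssim\delta^{-1/\rho}A^2$ in $L^s\ell^\rho$.

By \eqref{Ric}, $R'$ is bounded, and hence \eqref{K} and \eqref{reg} give $\#Z\lesssim1/\delta$. For every $n$, the Hausdorff--Young and H\"older inequalities and Lemma \ref{JN} give $\|u_I(n,\cdot)\|_{L^{2s}}\lesssim\delta^{-C\eps}\delta^{1/(2s)}A$. Since $s\le\rho$, we get
\[
\|1_Zu_Iu_{\tilde I}\|_{L^s\ell^\rho}\le\|1_Zu_Iu_{\tilde I}\|_{L^s\ell^s}\lesssim(\#Z)^{1/s}\delta^{1/s-2C\eps}A^2\lesssim\delta^{-2C\eps}A^2 .
\]
Take $2C\eps\le1/\rho$. Then by \eqref{exps}
\begin{equation}\label{pair}
\|u_Iu_{\tilde I}\|_{L^s\ell^\rho}\lesssim\delta^{2/p}\tau^{2/p_1}.
\end{equation}

\emph{One scale.} The spectrum of $u_Iu_{\tilde I}$ in $t$ lies in $-(I+\tilde I)$. For fixed $\delta$ the doubles of these intervals have bounded overlap. Let $\Pi_i$ be smooth Fourier cutoffs in $t$ adapted to them. The map $(F_i)\mapsto\sum_i\Pi_iF_i$ is bounded from $\ell^2(L^2\ell^2)$ to $L^2\ell^2$, and from $\ell^1(L^a\ell^\infty)$ to $L^a\ell^\infty$ for $1\le a\le\infty$. By interpolation it is bounded from $\ell^{\rho'}(L^s\ell^\rho)$ to $L^s\ell^\rho$.

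The numbers $\tau$ are at most $2$, their sum over all pairs is $O(|F|/\delta)$, and $2\rho'/p_1>1$. Thus \eqref{pair} gives
\[
\Bigl\|\sum_{I\sim\tilde I,\ |I|=\delta}u_Iu_{\tilde I}\Bigr\|_{L^s\ell^\rho}\lesssim\delta^{2/p}\min\left\{(|F|/\delta)^{2/p_1},(|F|/\delta)^{1/\rho'}\right\}.
\]

\emph{All scales.} Since $1/\rho'<2/p<2/p_1$, the sum over dyadic $\delta$ is $O(|F|^{2/p})$. We have proved that
\[
\|\mathcal E\bg\|_{L^q\ell^r}\lesssim|F|^{1/p}\quad\text{whenever }|\bg|\le1_F,
\]
for all exponents as in (1). Note that $p<4<q$. If $q<r$, we fix $r$, use this bound for two nearby values of $q$, and apply the Marcinkiewicz interpolation theorem to $\bg\mapsto\|\mathcal E\bg(\cdot,t)\|_{\ell^r}$. If $q=r$, we interpolate along the line $q=r$ instead.
\end{proof}

\section{Proof of the Main Theorems}\label{sec proof}

Let $k_j$, $j\in\mathbb Z$, be the increasing geometric sequence with $k_0=1$ for which the intervals $k_j^2\Delta$ tile $(0,\infty)$. The estimate \eqref{Str} is invariant under scaling. So the estimate for $V$ on a set $k_j^2S_j$, $S_j\subset\Delta$, is equivalent to the estimate for
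\[
V^{(j)}(x)=k_j^{-2}V(x/k_j)
\]
on $S_j$, with the same constant. Choose $x_j\ge0$ so that both tails $V^{(j)}(\pm(x_j+\cdot))$ satisfy \eqref{small}. Since $V\in L^1+L^2$, for large $j$ we can take $x_j=0$, and then $\nu=O(1/k_j)$.

\emph{One block.} Suppose that $S_j$ is uniform for both tails. By \eqref{Rm}, the boundary values on $S_j$ of the Weyl functions at $\pm x_j$ stay in a compact subset of $\C^+$. The same is then true at $0$, so \eqref{exp} and \eqref{Pl} apply. For $x\in[x_j+n,x_j+n+1]$ we have
\[
\frac{\psi(x,k)}{2k}=\mathbf e(x,\lambda)\bT(n,0;\lambda)\bg(\lambda),
\]
where $|\bg|\lesssim|\psi(0,k)|+|\psi'(0,k)|$, and the row $\mathbf e$ is analytic and bounded in $\lambda\in D$ uniformly in $x$. For $0\le x\le x_j$ the same formula holds with $n=0$. Expand
\[
\mathbf e(x,\lambda)=\sum_l\mathbf e_l(x)(\lambda-1)^l,\qquad|\mathbf e_l(x)|\lesssim4^l,
\]
and recall that $|\lambda-1|\le2^{-7}$ on $\Delta$. Split $S_j$ into finitely many $\eps$-regular pieces and apply Theorem \ref{core} to $(\lambda-1)^l\bg$ on each piece. The left half-line is treated in the same way. For all exponents as in Theorem \ref{core}, we obtain for the solution \eqref{exp}
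\begin{equation}\label{block}
\|u\|_{L^q_tL^r_x}\le C_j\bigl\||\psi(0,\cdot)|+|\psi'(0,\cdot)|\bigr\|_p .
\end{equation}
For $p=2$ this is \eqref{Str} with $6\le r<\infty$. The range $2\le r<6$ follows by interpolation with the conservation of the $L^2$ norm.

\begin{proof}[Proof of Theorem \ref{LAP}]
Only finitely many of the sets $S_j=\Delta\cap k_j^{-2}S$ are nonempty. The hypothesis on $m_\pm$ passes to the Weyl functions at $\pm x_j$. By \eqref{Rm} and Lemma \ref{uniform}(2), each $S_j$ is uniform for both tails, and \eqref{block} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(1) For large $j$ let $U_\pm$ be the functions of Lemma \ref{U} for the two tails of $V^{(j)}$. Let $X_j$ be the set of $\lambda\in\Delta$ such that $U_\pm(z_J)\le k_j^{-1/2}$ for all dyadic $J\ni\lambda$. By Lemmas \ref{Herg} and \ref{U},
\[
|\Delta\setminus X_j|\lesssim k_j^{-3/2}.
\]
Fix a large $j_0$. By Lemma \ref{uniform}(1), for each $j\ge-j_0$ there is a compact set $S_j$ which is uniform for both tails. We take $S_j\subset X_j$ with $|\Delta\setminus S_j|\lesssim k_j^{-3/2}$ for $j>j_0$, and we make $|\Delta\setminus S_j|$ as small as we please for $|j|\le j_0$. The set $S=\bigcup_{j\ge-j_0}k_j^2S_j$ is closed. The omitted momenta have measure
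\[
\lesssim k_{-j_0}+\sum_{|j|\le j_0}k_j|\Delta\setminus S_j|+\sum_{j>j_0}k_j^{-1/2},
\]
which can be made less than $\delta_0$.

If $j>j_0$ and $J$ meets $S_j$, then $\K(z_J)$ and $|R(0,z_J)|^2$ are at most $k_j^{-1/2}$. So $S_j$ is $O(k_j^{-1/4})$-regular in $I_0=\Delta$, and the functions $m_\pm/k$ of $V^{(j)}$ are close to $\ii$ on $S_j$. Hence, for each $r\in[6,\infty)$, no splitting is needed when $j$ is large, and the constants in \eqref{Pl} and \eqref{block} are bounded in $j$.

The function $u_j=\ee^{-\ii tH}1_{k_j^2S_j}(H)f$ has its spectrum in $t$ in $-k_j^2\Delta$. By the Littlewood--Paley inequality in $L^q(\R;L^r)$ \cite{BCP62} and Minkowski's inequality,
\[
\Bigl\|\sum_ju_j\Bigr\|_{L^q_tL^r_x}^2\lesssim\sum_j\|u_j\|_{L^q_tL^r_x}^2\lesssim\sum_j\|1_{k_j^2S_j}(H)f\|_2^2\le\|f\|_2^2 .
\]
The range $r<6$ follows as before.

(2) The essential spectrum of $H$ is $[0,\infty)$, and countably many sets of the form $k_j^2S_j$, with $S_j$ uniform for both tails, cover almost all of it. Consider the vectors $f$ whose spectral support lies in one of these sets and for which $\psi(0,k)$ and $\psi'(0,k)$ in \eqref{exp} are bounded. They span a dense subspace of the a.c.\ subspace. For such $f$ the right hand side of \eqref{block} is finite for every $p$.
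\end{proof}

\section{Smooth potentials and counterexamples}\label{sec ex}

\begin{proof}[Proof of Theorem \ref{BV}]
Moving a compactly supported piece of $V_2$ into $V_1$, we may assume that $|V_2|\le c\lambda_0$ with $c$ small. For $k^2\ge\lambda_0/2$ put $\xi(x,k)=(k^2-V_2(x))^{1/2}$ and $\Xi=\int_0^x\xi$. Write solutions of \eqref{ODE} as
\[
\psi=a_+\ee^{\ii\Xi}+a_-\ee^{-\ii\Xi},\qquad\psi'=\ii\xi\left(a_+\ee^{\ii\Xi}-a_-\ee^{-\ii\Xi}\right).
\]
Then $\mathbf a=(a_+,a_-)^T$ solves a linear system with coefficients $O(w(x)/k)$, where $w=|V_1|+|V_2'|\in L^1$. Solving the corresponding Volterra equations from $\pm\infty$ (Levinson's theorem, see \cite{Ea89}), one sees as usual that $m_\pm$ are continuous up to $[\lambda_0,\infty)$, that $\im m_\pm>0$ there, and that $m_\pm/k\to\ii$ as $k\to\infty$. So \eqref{exp} and \eqref{Pl} hold with $S=[\lambda_0,\infty)$. By Gronwall's inequality,
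\[
\|\mathbf a(0,\cdot)\|_{L^2(\mathrm dk)}\lesssim\|f\|_2,\qquad\|\partial_x\mathbf a(x,\cdot)\|_{L^2(\mathrm dk)}\lesssim w(x)\|f\|_2 .
\]
Write $\mathbf a(x)=\mathbf a(0)+\int_0^x\partial_y\mathbf a\dd y$ and use Minkowski's inequality. The endpoint estimate is thereby reduced to the boundedness from $L^2$ to $L^4_tL^\infty_x$ of
\[
g\mapsto\int_{k\ge\sqrt{\lambda_0}}\ee^{\pm\ii\Xi(x,k)-\ii tk^2}g(k)\dd k .
\]
As in Lemma \ref{model}, it suffices to show that $\int\ee^{\ii\Psi}\dd k=O(|t|^{-1/2})$ over any bounded subinterval, where $\Psi=\int_y^x\xi-tk^2$. Put $X=|x-y|$. We have $\partial_k\xi=1+O(c)$ and $\partial_k^2\xi=O(c\lambda_0k^{-3})$.

Where $k\ge X/(10|t|)$ we get $|\Psi''|\ge|t|$, and van der Corput's lemma applies. On the remaining interval $|\Psi'|\ge X/2$ and $\int|\Psi''|\dd k\lesssim X$. So that part of the integral is $\lesssim\min\{1/X,X/|t|\}\le|t|^{-1/2}$. This proves the endpoint estimate, and the others follow by interpolation.
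\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
(1) We use the familiar fact that a slow quantum particle is reflected by a steep downward step. Let $M$ be large and $a=\arctan(1/M)$. Let $Q$ equal $1+M^2$ for $x<a$, zero on $(a,\pi)$, and $1-M^2$ for $x>\pi$. The equation $-\psi''+Q\psi=\psi$ has a solution which is given on these three intervals by
\[
\ee^{M(x-a)}\sin a,\qquad\sin x,\qquad-M^{-1}\sin M(x-\pi).
\]
Put $f_*=1_{[0,\pi]}\sin x$ and $f=\chi(x/M)\psi$, where $\chi\in C_c^\infty$ equals $1$ near $0$. Then $f-f_*$ and $-f''+Qf-f$ are $O(M^{-1/2})$ in $L^2$. Smoothing $Q$ slightly and letting $M\to\infty$, we get smooth nonincreasing $Q_j$ and functions $f_j\in H^2$, with $Q_j'$ and $f_j$ supported in some $(-L_j,L_j)$, such that
\begin{equation}\label{quasi}
f_j\to f_*,\qquad-f_j''+Q_jf_j-f_j\to0\quad\text{in }L^2 .
\end{equation}

Let $y_j\to\infty$ rapidly, and put $\kappa_j=4L_j/y_j$ and $Y_j=[3y_j/4,5y_j/4]$. Take an even function $V_0\asymp\langle x\rangle^{-\gamma}$, nonincreasing in $|x|$, which satisfies the required derivative bounds and is constant on each $Y_j$. Put
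\[
V(x)=V_0(x)+\sum_j\kappa_j^2\left\{Q_j(\kappa_j(|x|-y_j))-Q_j(+\infty)\right\}.
\]
The $j$th term is nonnegative, nonincreasing in $|x|$ and supported in $|x|\le2y_j$. Its $l$th derivative is $O_{j,l}(y_j^{-2-l})$. Since $\gamma<2$, we can choose $y_j$ so that this is at most $2^{-j}\langle x\rangle^{-\gamma-l}$ for all $l\le j$. Then $V$ has the stated properties. The spectrum on $(0,\infty)$ is purely a.c.\ by the previous proof. Since $V>0$, there is no negative spectrum and $0$ is not an eigenvalue.

On $Y_j$ the potential equals $\kappa_j^2Q_j(\kappa_j(x-y_j))$ plus a constant. The estimate \eqref{Str} with $P=I$ is invariant under translation, scaling and adding a constant to $V$. If it held for $H$, it would hold with one constant for operators $H_j$ whose potentials equal $Q_j$ on $(-L_j,L_j)$. By \eqref{quasi}, $\ee^{-\ii tH_j}f_j\to\ee^{-\ii t}f_*$ in $L^2$, uniformly on bounded time intervals. By Fatou's lemma $\ee^{-\ii t}f_*$ would lie in $L^q_tL^r_x$, which is false for $q<\infty$.

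(2) We use the following special case of the theorem of Killip and Simon \cite[Theorem 1.2]{KS09}. If $g\ge0$ is integrable and supported in $[1,2]$, then $(\pi^{-1}\sqrt\lambda+g(\lambda))\dd\lambda$ on $[0,\infty)$ is the Dirichlet spectral measure of a potential in $L^2(0,\infty)$. Take a dense sequence $\lambda_j$ in $(1,2)$ and
\[
g(\lambda)=1_{[1,2]}(\lambda)\sum_j\frac{2^{-j}}{|\lambda-\lambda_j|\log^2(|\lambda-\lambda_j|/2)} .
\]
Extend the potential evenly to $\R$. On odd functions $H$ reduces to the Dirichlet operator, so these functions belong to the a.c.\ subspace.

Let $\varphi\neq0$ be an odd test function which is nonnegative for $x>0$ and supported close to $0$. Its spectral measure $\mu$ satisfies $\mathrm d\mu\gtrsim g\dd\lambda$ on $[1,2]$. For an interval $J'\subset J$ and $f=1_{J'}(H)\varphi$ we have $\|f\|_2^2=\mu(J')$ and
\[
|\langle\ee^{-\ii tH}f,\varphi\rangle|\ge\mu(J')/2\qquad\text{for }|t|\le1/|J'|.
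\]
So \eqref{Str} would imply $\mu(J')\lesssim|J'|^{2/q}$. But if $J'$ is centered at a fixed $\lambda_j\in J$, then $\mu(J')\gtrsim1/\log(1/|J'|)$ as $|J'|\to0$. This is a contradiction.
\end{proof}

\section{Concluding remarks}\label{sec concl}

We close with the questions that our arguments leave open.

1. For general $V\in L^1+L^2$ we obtain the endpoint bound $L^4_tL^\infty_x$ only on a dense subspace, with an $L^p$ norm, $p>2$, of the spectral data on the right hand side. At the endpoint $s=2$, and both the series in Lemma \ref{transfer} and the sum over scales diverge. We do not know whether Theorem \ref{main}(1) holds for $r=\infty$.

2. The potential in Theorem \ref{counter}(1) is monotone but has plateaus. It does not satisfy a strict repulsion condition such as $-xV'\gtrsim V$. So we say nothing about zero energy for potentials like $\langle x\rangle^{-\gamma}$, a case discussed in \cite{HT26}.

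3. Sections \ref{sec sys}--\ref{sec sum} rely on the form \eqref{sys} of the system and on the monotonicity and curvature of the phase. We expect them to apply to square summable perturbations of periodic Schr\"odinger and Jacobi operators, away from band edges and inflection points of the quasi-momentum, but we have not written this out.

\end{document}
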